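\documentclass[11pt,reqno]{amsproc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{bigtheorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cU}{\mathcal U}
\newcommand{\cN}{\mathcal N}
\newcommand{\fd}{\mathfrak d}
\newcommand{\ep}{\varepsilon}
\newcommand{\p}{\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\bullpar}[1]{\medskip\noindent$\bullet$ \textbf{#1.}}

\begin{document}

\title[Linear stability of Taylor--Couette and Keplerian flows]{Linear stability of Taylor--Couette and Keplerian flows for the three-dimensional Euler equations}
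\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35Q31, 76E07, 76U05, 35P05}
\keywords{Rayleigh's criterion, Taylor--Couette flow, Keplerian flow, limiting absorption principle}

\begin{abstract}
Rayleigh's criterion decides the stability of a rotating ideal fluid under axisymmetric perturbations. We prove that for the Taylor--Couette flow it decides spectral stability under all three-dimensional perturbations, for every gap between the cylinders. When the criterion holds strictly, the linearised Euler evolution grows at most polynomially in the energy space. The same bound holds for Keplerian rotation. The proof is a limiting absorption principle governed by a local Richardson number $\cJ(r)$, uniform in both wavenumbers and across the thresholds $\cJ=0$ and $\cJ=\frac14$. As a further application, we improve the subexponential bound of Gallay and Smets for columnar vortices in $\R^3$, including the Lamb--Oseen vortex, to a polynomial one.
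\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the linear stability of an ideal incompressible fluid rotating between two coaxial cylinders with angular velocity $\Omega(r)$. Rayleigh \cite{Ray} argued in 1917 that axisymmetric perturbations are stable when the square of the angular momentum $r^2\Omega$ increases outwards. This criterion is routinely applied to the Taylor--Couette flow and to Keplerian rotation, the basic model of an accretion disc. However, it says nothing about perturbations that depend on the angle. Howard and Gupta \cite{HG} examined the general three-dimensional problem in 1962 and left it open. To our knowledge it has remained open for both flows.

We settle it for both. The Taylor--Couette flow has an unstable mode if and only if it violates Rayleigh's criterion, and Keplerian rotation has none. For Keplerian rotation, and for Taylor--Couette flows that satisfy the criterion strictly, finite-energy perturbations grow at most polynomially. The method comes from the analysis of stratified shear flows by Enciso and Nualart \cite{EN}, with rotation playing the role of buoyancy.

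\subsection{The linearised Euler equations}

We use cylindrical coordinates in the domain $\{r_1<r<r_2\}\subset\R^3$, where $0<r_1<r_2<\infty$. Every field $r\Omega(r)e_\theta$ is a steady solution of the Euler equations. Its vorticity and its Rayleigh discriminant are
\[
W=2\Omega+r\Omega',\qquad \Phi=2\Omega W=r^{-3}(r^4\Omega^2)',
\]
and Rayleigh's criterion reads $\Phi\ge0$. The linearised equations are
\begin{equation}\label{eq:lin}
\begin{aligned}
(\p_t+\Omega\p_\theta)u_r-2\Omega u_\theta+\p_rp&=0,\\
(\p_t+\Omega\p_\theta)u_\theta+Wu_r+r^{-1}\p_\theta p&=0,\\
(\p_t+\Omega\p_\theta)u_z+\p_zp&=0,
\end{aligned}
\end{equation}
with $\operatorname{div}u=0$ and $u_r=0$ on the walls. We write them as $\p_tu=Lu$ in the space $X$ of divergence-free $L^2$ fields tangent to the walls. The energy identity gives
\begin{equation}\label{eq:C0}
\|e^{tL}\|\le e^{C_0t}\quad(t\ge0),\qquad C_0:=\tfrac12\sup|r\Omega'|.
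\end{equation}
On fields proportional to $e^{im\theta+ikz}$, with $m\in\mathbb Z$ and $k\in\R$, the operator $L$ acts as a bounded operator $L_{m,k}$, which also obeys \eqref{eq:C0}. The flow is \emph{spectrally stable} if no $L_{m,k}$ has an eigenvalue with positive real part.

For $m\neq0$ the relevant quantity is the \emph{local Richardson number}
\[
\cJ(r):=\frac{k^2}{m^2}\,j(r),\qquad j(r):=\frac{\Phi(r)}{\Omega'(r)^2}.
\]
A mode with $\cJ\ge\frac14$ everywhere is stable \cite{HG}, but this condition fails whenever $|k/m|$ is small. Gallay and Smets \cite{GS1} treated all modes for vortices in $\R^3$ with decreasing vorticity and \emph{decreasing} $j$. For the Taylor--Couette flows with $\Phi>0$ and $\Omega'\ne0$, and for Keplerian rotation, $j$ is strictly increasing.

\subsection{Main results}

The Taylor--Couette flows are the profiles $\Omega=A+Br^{-2}$, for which $W=2A$ and $\Phi=4A\Omega$.

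\begin{bigtheorem}\label{thm:couette}
For all $0<r_1<r_2$ and $A,B\in\R$, the flow $\Omega=A+Br^{-2}$ is spectrally stable if and only if $\Phi\ge0$ on $[r_1,r_2]$, that is, if and only if
\[
\Omega(r_1)\Omega(r_2)\ge0\qquad\text{and}\qquad r_2^2|\Omega(r_2)|\ge r_1^2|\Omega(r_1)|.
\]
\end{bigtheorem}

The necessity of the condition is classical, and the new statement is its sufficiency. To bound the whole evolution we assume one of the following hypotheses.
\begin{itemize}
\item HC: $\Omega=A+Br^{-2}$, with $A>0$, $B\neq0$ and $\Omega>0$ on $[r_1,r_2]$.
\item HK: $\Omega$ is smooth, $\Omega,W>0$ and $\Omega',W'<0$ on $[r_1,r_2]$. Moreover, for $r_1\le r_0<r\le r_2$ and $y:=\Omega(r_0)-\Omega(r)$,
\begin{equation}\label{eq:HK}
\big(r\Omega'(r)\big)^2\Big(\frac{j(r)}{j(r_0)}-1\Big)\le4y^2+2r\big(|W'(r)|+|\Omega'(r)|\big)y .
\end{equation}
\end{itemize}

\begin{remark}
Up to the reflection $\theta\mapsto-\theta$, HC covers every Taylor--Couette flow with $\Phi>0$ except rigid rotation, which conserves the $L^2$ norm of $u$.

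HK holds in every annulus for $\Omega=r^{-q}$ with $1\le q<2$. This includes Keplerian rotation ($q=\frac32$) and flat rotation curves ($q=1$). Indeed, $W=(2-q)\Omega$ and $j$ is proportional to $r^2$. With $\nu=(r/r_0)^q-1$, inequality \eqref{eq:HK} becomes
\[
q^2\big((1+\nu)^{2/q}-1\big)\le4\nu^2+2q(3-q)\nu .
\]
Since $1<2/q\le2$, Taylor's formula bounds the left side by $2q\nu+(2-q)\nu^2$.
\end{remark}

\begin{bigtheorem}\label{thm:growth}
Assume HC or HK. Then the flow is spectrally stable, and there is $C>0$ such that
\begin{equation}\label{eq:poly}
\|e^{tL}u_0\|_{L^2}\le C(1+t)^9\|u_0\|_{L^2}\qquad\text{for all }u_0\in X,\ t\ge0 .
\end{equation}
\end{bigtheorem}

We make three comments. First, no smallness is assumed on the gap or on the shear, and no derivative is lost. The bound is proved for each $L_{m,k}$ with the same constant, so it also holds for perturbations of any axial period.

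Second, some growth is unavoidable. Under HC the axial vorticity of the mode $(m,k)=(1,0)$ is transported. Take a planar datum with vorticity $e^{iT\Omega(r)}\omega_0(r)$, where $0\ne\omega_0\in C_c^\infty$. Its norm is $O(1/T)$ at time $0$ and of order one at time $T$, so $\|e^{TL_{1,0}}\|\gtrsim T$. This is the Orr mechanism. We do not expect the exponent $9$ to be optimal.

Third, for the borderline Taylor--Couette flows on which $\Phi$ vanishes somewhere we prove only spectral stability. We make no claim about power laws with $q<1$.

\subsection{Refinements and further estimates}

The method also applies to columnar vortices that fill the whole space, under the following hypothesis.
\begin{itemize}
\item HV: $W\in C^2(0,\infty)$ satisfies $W>0$ and $W'<0$, the functions $W$ and $rW'$ are bounded, $\Omega(r)=r^{-2}\int_0^rW(\varrho)\varrho\,d\varrho$, and $j$ is non-increasing.
\end{itemize}
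The assumptions of \cite{GS1} imply HV. They are verified there for the Lamb--Oseen vortex $W=2e^{-r^2}$ and the Kaufmann--Scully vortex $W=2(1+r^2)^{-2}$. For this class, Gallay and Smets \cite{GS2} proved that $\|e^{tL}\|\le C_\epsilon e^{\epsilon t}$ for every $\epsilon>0$.

\begin{bigtheorem}\label{thm:vortex}
Assume HV, and let $X$ be the space of divergence-free fields in $L^2(\R^3)$. Then \eqref{eq:poly} holds.
\end{bigtheorem}

\subsection{A heuristic picture of the critical layer}

A neutral mode with angular phase speed $c$ is singular at the radius $r_c$ where $\Omega(r_c)=c$. Near that radius its radial velocity is a combination of two branches,
\[
|r-r_c|^{\alpha}\quad\text{and}\quad|r-r_c|^{1-\alpha},\qquad\alpha(1-\alpha)=\cJ(r_c).
\]
As Miles \cite{Miles} found for stratified flows, such a mode can be a limit of unstable modes only if $\cJ(r_c)\le\frac14$ and a single branch is present. To exclude it, it is enough that neither branch vanishes on \emph{one} side of $r_c$.

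For the Taylor--Couette flow this happens on the inner side, where $\cJ$ is smaller. For Keplerian rotation it happens on the outer side, where the vorticity gradient and the curvature compensate for the growth of $\cJ$. In both cases we use that $|m|\ge1$.

\subsection{Literature review}

The classical theory is presented in \cite[Chapter 3]{DR} and surveyed in \cite{Gal}. Synge \cite{Syn} established Rayleigh's criterion for the linearised axisymmetric problem. Asymptotic criteria for non-axisymmetric instability are given in \cite{LS,BG}, and decay estimates for axisymmetric perturbations of columnar vortices in \cite{MRZ}. Experiments find quasi-Keplerian flows to be laminar at very large Reynolds numbers \cite{JBSG}. On the other hand, Rayleigh-stable Taylor--Couette flows can be destabilised by stratification \cite{MMY}, and some of them by viscosity \cite{Deg}. These effects are absent from \eqref{eq:lin}.

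From \cite{EN} we take the overall scheme. One factors out the power of the distance to the critical layer dictated by the local Richardson number, and uses a sign condition on one side of that layer. A limiting absorption principle is then proved by contradiction, uniformly over the \emph{fragile} ($\cJ\to0$), \emph{weak} ($\cJ<\frac14$), \emph{mild} ($\cJ\approx\frac14$) and \emph{strong} ($\cJ>\frac14$) regimes. Unstable eigenvalues are finally removed by continuation in a parameter.

The exclusion of singular neutral modes by monotonicity goes back to Yih \cite{Yih}, and it is combined with a continuation argument in \cite{GS1}. Our weighted identity extends those of Howard \cite{How} and Howard--Gupta \cite{HG}, which correspond to the exponents $0$, $\frac12$ and $1$.

Two ingredients are new. We use the critical-layer exponent as a multiplier at \emph{non-real} phase speeds. This replaces the Green's functions of \cite{EN} by one G{\aa}rding inequality, valid even when the critical layer touches a wall. We also prove the one-sided sign condition for flows with increasing $j$.

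\subsection{Organization of the paper}

Section \ref{sec:sketch} reduces the problem to an estimate for an ordinary differential operator and derives the weighted identity. Section \ref{sec:easy} treats the parameters for which a fixed exponent suffices. The sign condition is proved in Section \ref{sec:sign}, and the limiting absorption principle in Section \ref{sec:LAP}. Section \ref{sec:spectrum} completes the estimate, and Section \ref{sec:growth} deduces the theorems.

\section{Main ideas and sketch of the proof}\label{sec:sketch}

Until the end of Section \ref{sec:spectrum} we assume HC, HK or HV. In each case
\[
\Omega>0,\quad W>0,\quad W'\le0,\quad\Omega'\neq0,\quad\text{and }\ \Omega,\ W,\ r\Omega',\ rW'\ \text{ are bounded}.
\]
Under HV, $2\Omega$ is a mean of $W$ over $(0,r)$, so $\Omega'<0$. We use the variable $s=\log r$, which ranges over an interval $I$, and a dot denotes $\p_s=r\p_r$. Integrals are over $I$ with respect to $ds$ unless stated otherwise. Implicit constants depend only on $\Omega$ and $I$.

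\subsection{Fourier decomposition and the Howard--Gupta equation}

The operator $L_{-m,-k}$ is the complex conjugate of $L_{m,k}$, and the case $m=0$ is elementary. So let $m\ge1$. We write the spectral parameter as $\lambda=-imc$ and set
\[
\beta=\frac{k^2}{m^2},\qquad h=\frac1{1+\beta r^2},\qquad\gamma=m(\Omega-c),\qquad\ep=\Re\lambda=m\Im c .
\]
Unless stated otherwise, $0<\ep\le\ep_1:=1+C_0$. Note that
\[
\Im\gamma=-\ep,\qquad\dot h=-2h(1-h),\qquad(1-h)\Phi=h\dot\Omega^2\cJ .
\]
Also, $\p_s(hW)$ is non-positive, and bounded uniformly in $\beta$.

The equation $(\lambda-L_{m,k})u=f$ reads
\begin{equation}\label{eq:res}
i\gamma u_r-2\Omega u_\theta+p'=f_r,\qquad i\gamma u_\theta+Wu_r+\frac{im}rp=f_\theta,\qquad i\gamma u_z+ikp=f_z .
\end{equation}
Put $\phi=ru_r$ and $\kappa=(m^2+k^2r^2)^{1/2}=m/\sqrt h$. For a vector $v$ let $v_\parallel=(mv_\theta+krv_z)/\kappa$ and $v_\perp=(krv_\theta-mv_z)/\kappa$. Incompressibility and the last two equations in \eqref{eq:res} give
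\begin{equation}\label{eq:recover}
u_\parallel=\frac{i\dot\phi}{r\kappa},\qquad i\gamma u_\perp=f_\perp-\frac{krW}\kappa u_r,\qquad\kappa^2p=-i\gamma\dot\phi+imW\phi-ir\kappa f_\parallel .
\end{equation}
We solve the second equation in \eqref{eq:res} for $u_\theta$, and insert $u_\theta$ and $p$ into the first. Since $W=2\Omega+\dot\Omega$, the result is
\begin{equation}\label{eq:HG}
\cH\phi=\frac{rf_r}{i\gamma}-\frac{2\Omega rf_\theta}{\gamma^2}+\frac{mWrf_\parallel}{\kappa\gamma^2}+\p_s\Big(\frac{rf_\parallel}{\kappa\gamma}\Big),
\end{equation}
where $\cH$ is the Howard--Gupta operator
\[
\cH\phi:=-m^{-2}\p_s(h\dot\phi)+\phi-\cU\phi,\qquad\cU:=\frac{|\p_s(hW)|}{m\gamma}+\frac{(1-h)\Phi}{\gamma^2}.
\]

\subsection{Functional spaces}

Let $Y$ be the completion of $C_c^\infty(I)$ in the norm
\[
\|\phi\|_Y^2=\int\big(m^{-2}h|\dot\phi|^2+|\phi|^2\big).
\]
In an annulus $Y=H^1_0(I)$. For $I=\R$, the space $Y$ contains every function of finite norm, because $h\le1$. By \eqref{eq:recover}, $\|\phi\|_Y$ is the norm of $(u_r,u_\parallel)$ in $L^2(r\,dr)$. Since $|\gamma|\ge\ep$, equations \eqref{eq:recover} and \eqref{eq:HG} yield
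\begin{equation}\label{eq:transfer}
\|u\|_{L^2}\lesssim\ep^{-1}\big(\|\phi\|_Y+\|f\|_{L^2}\big),\qquad\|\cH\phi\|_{Y^*}\lesssim\ep^{-2}\|f\|_{L^2}.
\end{equation}
The core of the paper is the following estimate, in which $m$ need not be an integer.

\begin{theorem}\label{thm:main}
For all real $m\ge1$, all $\beta\ge0$, all $c$ with $0<\ep\le\ep_1$ and all $\phi\in Y$,
\begin{equation}\label{eq:main}
\|\phi\|_Y\lesssim\ep^{-6}\,\fd,\qquad\fd:=\|\cH\phi\|_{Y^*}.
\end{equation}
\end{theorem}

As $\cH:Y\to Y^*$ is bounded, it suffices to consider $\phi\in C_c^\infty(I)$. Testing $\cH\phi$ with $\phi$ gives
\begin{equation}\label{eq:B0}
\|\phi\|_Y^2-\int\cU|\phi|^2=\langle\cH\phi,\phi\rangle,\qquad|\langle\cH\phi,\phi\rangle|\le\fd\|\phi\|_Y ,
\end{equation}
and in particular
\begin{equation}\label{eq:basic}
\|\phi\|_Y^2\lesssim\ep^{-1}\int\frac{|\phi|^2}{|\gamma|}+\fd\|\phi\|_Y .
\end{equation}
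It remains to control the integral on the right.

\subsection{The weighted identity}

Choose an orientation $\sigma\in\{1,-1\}$ and put
\[
x=\sigma\Omega,\qquad\zeta=\sigma\Re c+i\Im c,\qquad w=\zeta-x=\rho e^{i\eta},\quad0<\eta<\pi .
\]
When $\sigma=-1$ we replace $\phi$ and $\cH$ by their complex conjugates, which changes neither side of \eqref{eq:main}. In both cases
\[
m^2\cH\phi=-\p_s(h\dot\phi)+\Big(m^2-\frac{\sigma\p_s(hW)}w-\frac{h\dot\Omega^2\cJ}{w^2}\Big)\phi,
\]
and $\rho=|\gamma|/m$, $\sin\eta=\ep/|\gamma|$, $\cos\eta=-\sigma\Re\gamma/|\gamma|$.

\begin{lemma}\label{lem:identity}
Let $\alpha\in[0,1]$ and let $g>0$ be a smooth function. Write $\phi=gw^\alpha F$ and set
\[
V=1-\frac{\p_s(h\dot g)}g,\qquad G=\sigma\p_s(hW)-\frac\alpha{g^2}\p_s(g^2h\dot x),\qquad\cB_\alpha=\langle\cH\phi,e^{-2i\alpha\eta}\phi\rangle .
\]
Then
\begin{equation}\label{eq:identity}
\begin{split}
m^2\Im\cB_\alpha=\int g^2\rho^{2\alpha}\Big[&\sin(2\alpha\eta)\big(h|\dot F|^2+(m^2-1+V)|F|^2\big)+\frac G\rho\sin((1-2\alpha)\eta)|F|^2\\
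&+\frac{h\dot\Omega^2(\cJ-\alpha(1-\alpha))}{\rho^2}\sin((2-2\alpha)\eta)|F|^2\Big],
\end{split}
\end{equation}
and
\begin{equation}\label{eq:Ba}
|\cB_\alpha|\lesssim\ep^{-1}\fd\|\phi\|_Y .
\end{equation}
\end{lemma}

\begin{proof}
Let $\Theta=gw^\alpha$. We have $\Theta\,\p_s(h\dot\phi)=\p_s(h\Theta^2\dot F)+\Theta\,\p_s(h\dot\Theta)F$ and
\[
\frac{\p_s(h\dot\Theta)}\Theta=\frac{\p_s(h\dot g)}g-\frac{\alpha\,\p_s(g^2h\dot x)}{g^2w}-\alpha(1-\alpha)\frac{h\dot\Omega^2}{w^2}.
\]
The complex conjugate of $e^{-2i\alpha\eta}\phi$ is $\Theta\overline F$. Hence
\[
m^2\cB_\alpha=\int g^2w^{2\alpha}\Big[h|\dot F|^2+\Big(m^2-1+V-\frac Gw-\frac{h\dot\Omega^2(\cJ-\alpha(1-\alpha))}{w^2}\Big)|F|^2\Big],
\]
whose imaginary part is \eqref{eq:identity}. Finally, $|\dot\eta|\le|\dot\Omega|/\rho\lesssim m/\ep$. Therefore $\|e^{-2i\alpha\eta}\phi\|_Y\lesssim\ep^{-1}\|\phi\|_Y$, which gives \eqref{eq:Ba}.
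\end{proof}

We record two facts for later use. By concavity,
\begin{equation}\label{eq:sin}
\sin(\vartheta\eta)\ge\vartheta\sin\eta\qquad(0\le\vartheta\le1).
\end{equation}
If $\dot\Omega<0$, $\sigma=-1$ and $g=1$, then $V=1$ and
\begin{equation}\label{eq:Gouter}
G=-(1-\alpha)\p_s(hW)-2\alpha\p_s(h\Omega)\ge h\big((1-\alpha)|\dot W|+2\alpha|\dot\Omega|\big).
\end{equation}

\subsection{The limiting absorption principle}

In an annulus we let $\alpha$ be the smaller exponent at the critical layer, or $\frac12$ in the strong regime. This removes the most singular negative term from \eqref{eq:identity}. As $\Im c\to0$, the angle $\eta$ tends to $0$ on one side of the critical layer and to $\pi$ on the other. On the first side the integrand is of order $\Im c$. On the second it need not be small, and there we need a sign. The result is coercivity up to a compact error, which we remove by a contradiction argument.

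\section{The fragile and strong regimes}\label{sec:easy}

The first lemma covers both the fragile regime and the phase speeds below the range of $\Omega$. We write $a_-=\max(-a,0)$.

\begin{lemma}\label{lem:fragile}
There is $b_0>0$ such that \eqref{eq:main} holds whenever
\begin{equation}\label{eq:fragile}
(1-h)\Phi\,(\Re\gamma)_-\le b_0\ep^3|\gamma|\qquad\text{on }I .
\end{equation}
\end{lemma}

\begin{proof}
Let
\[
P=\frac{|\p_s(hW)|}{m|\gamma|^2}+\frac{2(1-h)\Phi|\Re\gamma|}{|\gamma|^4}.
\]
Then $\Re\cU\le|\gamma|P$, and by \eqref{eq:fragile},
\[
\ep^{-1}\Im\cU=P-\frac{4(1-h)\Phi(\Re\gamma)_-}{|\gamma|^4}\ge P-4b_0 .
\]
There is $R\ge1$, depending only on $\Omega$, such that $|\cU|\le\frac12$ wherever $|\gamma|\ge R$. With $b_0=1/(16R)$ we obtain
\[
\Re\cU\le\tfrac12+RP\le\tfrac34+R\ep^{-1}\Im\cU\qquad\text{on }I.
\]
The real and imaginary parts of \eqref{eq:B0} now give $\frac14\|\phi\|_Y\le(1+R\ep^{-1})\fd$.
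\end{proof}

\begin{lemma}\label{lem:above}
Estimate \eqref{eq:main} holds if $\Re c\ge\sup\Omega$.
\end{lemma}

\begin{proof}
Here $\Re\gamma\le0$, so $\Re\cU\le(1-h)\Phi|\Re\gamma||\gamma|^{-3}$. By \eqref{eq:B0},
\[
\|\phi\|_Y^2\lesssim\ep^{-1}\int(1-h)\frac{|\Re\gamma|}{|\gamma|^2}|\phi|^2+\fd\|\phi\|_Y .
\]
Apply \eqref{eq:identity} with $\sigma=1$, $\alpha=1$ and $g=r$. Then $\eta\le\pi/2$, $G=2\Omega\dot h\le0$, and $m^2-1+V=m^2-h-\dot h\ge m^2(1-h)$. Hence
\[
\Im\cB_1\ge\int(1-h)\sin(2\eta)|\phi|^2=2\ep\int(1-h)\frac{|\Re\gamma|}{|\gamma|^2}|\phi|^2 .
\]
By \eqref{eq:Ba} we conclude that $\|\phi\|_Y\lesssim\ep^{-3}\fd$.
\end{proof}

\begin{lemma}\label{lem:howard}
Estimate \eqref{eq:main} holds if $\cJ\ge\frac14$ on $I$. Moreover, for any $\beta\ge0$, the operator $\cH$ is injective when $\ep\ge\ep_1$.
\end{lemma}

\begin{proof}
With $\alpha=\frac12$ and $g=1$, identity \eqref{eq:identity} gives
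\[
\Im\cB_{1/2}\ge\ep\int\Big(1+\frac{h\dot\Omega^2(\cJ-\frac14)}{|\gamma|^2}\Big)\frac{|\phi|^2}{|\gamma|}.
\]
The first claim follows from \eqref{eq:Ba} and \eqref{eq:basic}. For the second, the bracket is at least $1-C_0^2/\ep^2>0$.
\end{proof}

\section{One-sided positivity at the critical layer}\label{sec:sign}

In this section and the next we assume HC or HK, so that $\overline I$ is compact. Let $\beta_0=1/(4\min j)$. Condition \eqref{eq:fragile} holds if $\Re c\le\min\Omega$. Since $1-h\le\beta r_2^2$, it also holds if $\beta/\ep^3$ is small. By Section \ref{sec:easy}, only the following parameters remain:
\begin{equation}\label{eq:range}
\ep^3\lesssim\beta\le\beta_0,\qquad\Re c=\Omega(s_c)\ \text{ for some }s_c\in\overline I .
\end{equation}
The subscript $c$ denotes evaluation at $s_c$. Define $\alpha\in(0,\frac12]$ and the functions $D,Q$ by
\[
\alpha(1-\alpha)=\min(\cJ_c,\tfrac14),\qquad D=h\dot\Omega^2\,\frac{\cJ-\cJ_c}{x-x_c},\qquad Q=G-D .
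\]
For $\beta\le\beta_0$ we have $h\gtrsim1$ and
\begin{equation}\label{eq:Dbound}
\|D\|_{C^1}+\|1-h\|_{C^1}\lesssim\beta\lesssim\alpha .
\end{equation}

\begin{proposition}\label{prop:sign}
There are a sign $\sigma$, a smooth function $g(s,\beta)>0$ on $\overline I\times[0,\beta_0]$ and constants $b,C>0$ with the following properties. One has $V\ge0$. Whenever $0<\beta\le\beta_0$ and $\cJ_c\le\frac14$,
\begin{align}
Q&\ge b\alpha-V(x-x_c)&&\text{where }x\ge x_c,\label{eq:S1}\\
Q&\ge b\alpha-C\alpha|x-x_c|&&\text{on }\overline I.\label{eq:S2}
\end{align}
\end{proposition}

\begin{proof}
We treat the two hypotheses separately.

\bullpar{Case HC} Rescaling time, we may assume $|B|=1$. Take
\[
\sigma=B,\qquad g=r^{3/4}h^{-1/2}.
\]
Since $\dot g/g=\frac74-h$, we find
\[
V=1-h(\tfrac74-h)^2+2h(1-h)(\tfrac74-2h)=(1-h)(1+h-3h^2)+\tfrac7{16}h .
\]
For $h\le\frac34$ both terms are non-negative. For $\frac34\le h\le1$ the first is at least $-\frac14$ and the second at least $\frac{21}{64}$. Thus $V\ge0$.

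Put $\tau=r^{-2}$ and $\mu=\sigma A$. Then $x=\mu+\tau$ and $\dot x=-2\tau$, so
\[
\tau^2\cJ=\frac{\beta\mu^2}\tau+\beta\mu,\qquad G=-4\mu h(1-h)-\alpha h\tau .
\]
Let $\tau>\tau_c$, which is the inner side. The function $\tau^2\cJ$ is decreasing in $\tau$, hence
\[
-D=4h\,\frac{\tau^2\cJ_c-\tau^2\cJ}{\tau-\tau_c}\ge4h\cJ_c(\tau+\tau_c).
\]
Moreover $1-h\le\beta/\tau$ and $\beta\mu\le\tau_c^2\cJ_c$. Therefore $4\mu h(1-h)\le4h\tau_c\cJ_c$, whatever the sign of $\mu$. Adding up,
\[
Q\ge4h\tau\cJ_c-\alpha h\tau=\alpha h\tau(3-4\alpha)\ge\alpha h\tau .
\]
This is an algebraic inequality in $\tau$, and it persists at $\tau=\tau_c$ by continuity. It proves \eqref{eq:S1}. By \eqref{eq:Dbound} we have $\|Q\|_{C^1}\lesssim\alpha$, and \eqref{eq:S2} follows.

\bullpar{Case HK} Take $\sigma=-1$ and $g=1$, so that $V=1$. On the outer side, $y=x-x_c\ge0$. Divide \eqref{eq:HK} by $y$; the resulting inequality extends to $y=0$ by continuity. Using $4h\cJ_c\le1$, we get
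\[
D\le y+2h\alpha(1-\alpha)\big(|\dot W|+|\dot\Omega|\big).
\]
Together with \eqref{eq:Gouter}, this gives
\[
Q+y\ge h\big((1-\alpha)(1-2\alpha)|\dot W|+2\alpha^2|\dot\Omega|\big)\gtrsim1,
\]
which proves \eqref{eq:S1}. For $\alpha$ below a small constant, \eqref{eq:Gouter} and \eqref{eq:Dbound} give $Q\gtrsim1$ on all of $\overline I$. For the remaining $\alpha$, \eqref{eq:S2} follows from $Q(s_c)\gtrsim1$ and $\|Q\|_{C^1}\lesssim1$.
\end{proof}

\section{The limiting absorption principle}\label{sec:LAP}

We keep these choices of $\sigma$, $g$ and $\alpha$, and write $\delta=\Im c=\ep/m$. Under \eqref{eq:range} we have $|s-s_c|\lesssim\rho\lesssim1$. Set
\[
\Lambda=(1-2\alpha)+(\cJ_c-\tfrac14)_+,\qquad\cN^2=\int\rho^{2\alpha-1}\big(|\dot F|^2+m^2|F|^2\big)+\Lambda\int\rho^{2\alpha-2}|F|^2 .
\]
The coefficient $\Lambda$ vanishes only at the threshold $\cJ_c=\frac14$. The next lemma is the G{\aa}rding inequality.

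\begin{lemma}\label{lem:garding}
Under \eqref{eq:range},
\begin{equation}\label{eq:garding}
\cN^2\lesssim\|F\|_{L^2}^2+\frac{m^2}{\alpha\delta}|\cB_\alpha| .
\end{equation}
\end{lemma}

\begin{proof}
In the last term of \eqref{eq:identity} we write
\[
h\dot\Omega^2(\cJ-\alpha(1-\alpha))=D(x-x_c)+h\dot\Omega^2(\cJ_c-\tfrac14)_+ .
\]
We have $x-x_c=-\rho\cos\eta$, $\delta=\rho\sin\eta$, and
\[
\cos\eta\,\sin((2-2\alpha)\eta)=\sin((1-2\alpha)\eta)+\sin\eta\,\cos((2-2\alpha)\eta).
\]
Recalling that $\alpha=\frac12$ when $\cJ_c>\frac14$, we obtain
\begin{equation}\label{eq:split}
\begin{split}
m^2\Im\cB_\alpha={}&\int g^2\rho^{2\alpha}\Big[\sin(2\alpha\eta)\big(h|\dot F|^2+(m^2-1)|F|^2\big)+\mathcal M|F|^2\Big]\\
&+\delta(\cJ_c-\tfrac14)_+\int\frac{g^2h\dot\Omega^2}{\rho^2}|F|^2-\delta\Re T,
\end{split}
\end{equation}
where
\[
\mathcal M=V\sin(2\alpha\eta)+\frac Q\rho\sin((1-2\alpha)\eta),\qquad T=\int g^2D\,w^{2\alpha-2}|F|^2 .
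\]

\bullpar{Estimates for $\mathcal M$} We claim that
\begin{equation}\label{eq:M}
\mathcal M\ge b\alpha(1-2\alpha)\frac\delta{\rho^2}-C\alpha\frac\delta\rho .
\end{equation}
If $\alpha=\frac12$, this is clear from $V\ge0$. Otherwise Proposition \ref{prop:sign} applies, and we split $Q=b\alpha+(Q-b\alpha)$. By \eqref{eq:sin}, the part $b\alpha$ yields the first term in \eqref{eq:M}.

Where $x\le x_c$, we have $\eta\le\pi/2$, so $0\le\sin((1-2\alpha)\eta)\le\delta/\rho$. By \eqref{eq:S2}, the rest of $\mathcal M$ is then at least $-C\alpha\delta/\rho$.

Where $x\ge x_c$, let $\widetilde V=\min(V,C\alpha)$. By \eqref{eq:S1} and \eqref{eq:S2}, $Q-b\alpha\ge\widetilde V\rho\cos\eta$. The rest of $\mathcal M$ is therefore at least
\[
\widetilde V\big(\sin(2\alpha\eta)+\cos\eta\,\sin((1-2\alpha)\eta)\big)=\widetilde V\sin\eta\,\cos((1-2\alpha)\eta)\ge-C\alpha\frac\delta\rho .
\]
This proves \eqref{eq:M}.

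\bullpar{Estimates for $T$} We have $w^{2\alpha-2}=\dot x^{-1}\p_s\Pi$, where
\[
\Pi=\frac{w^{2\alpha-1}-1}{1-2\alpha}=-\log w\int_0^1w^{(2\alpha-1)\vartheta}\,d\vartheta .
\]
The second expression also covers $\alpha=\frac12$. It shows that $|\Pi|\lesssim\ell\rho^{2\alpha-1}$, with $\ell=1+|\log\rho|$. Integrating by parts and using \eqref{eq:Dbound},
\[
|T|\lesssim\alpha\int\ell\rho^{2\alpha-1}\big(|F||\dot F|+|F|^2\big).
\]

\bullpar{End of proof} By \eqref{eq:sin}, $\sin(2\alpha\eta)\ge2\alpha\delta/\rho$. We divide \eqref{eq:split} by $\alpha\delta$ and apply Young's inequality to the bound for $T$. This gives
\[
\cN^2\lesssim\int\ell^2\rho^{2\alpha-1}|F|^2+\frac{m^2}{\alpha\delta}|\cB_\alpha| .
\]
Fix a small $\vartheta>0$. If $\alpha\le\frac14$, then $\Lambda\ge\frac12$ and $\ell^2\rho^{2\alpha-1}\le\vartheta\rho^{2\alpha-2}+C_\vartheta$. If $\alpha\ge\frac14$, then $\int\ell^2\rho^{2\alpha-1}\lesssim1$, while $\|F\|_{L^\infty}^2\le\vartheta\|\dot F\|_{L^2}^2+C_\vartheta\|F\|_{L^2}^2$ and $\rho^{2\alpha-1}\gtrsim1$. In both cases the integral on the right is at most $C\vartheta\cN^2+C_\vartheta'\|F\|_{L^2}^2$, and \eqref{eq:garding} follows.
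\end{proof}

\begin{proposition}\label{prop:LAP}
There is $\delta_0>0$ such that \eqref{eq:main} holds, uniformly in $m\ge1$ and $\beta\ge0$, whenever $0<\Im c\le\delta_0$ and $\ep\le\ep_1$.
\end{proposition}

\begin{proof}
Suppose not. Then there are sequences of parameters and functions with
\[
\delta_n\to0,\qquad\|\phi_n\|_Y=1,\qquad\fd_n=o(\ep_n^6).
\]
By Section \ref{sec:easy}, the parameters satisfy \eqref{eq:range} for large $n$.

Since $\int|\gamma|^{-1}|\phi|^2\lesssim m^{-3}\cN^2$, inequality \eqref{eq:basic} gives $\cN_n^2\gtrsim m_n^3\ep_n$. By \eqref{eq:Ba} and $\alpha_n\gtrsim\ep_n^3$, the last term in \eqref{eq:garding} is $O(m_n^3\ep_n^{-5}\fd_n)=o(m_n^3\ep_n)$. Hence
\[
m_n^3\ep_n\lesssim\cN_n^2\lesssim\|F_n\|_{L^2}^2 .
\]
As $\cN_n^2\gtrsim m_n^2\|F_n\|_{L^2}^2$, the sequence $m_n$ is bounded.

We now divide $\phi_n$ by $\|F_n\|_{L^2}\gtrsim\ep_n^{1/2}$. After this normalisation $\|F_n\|_{L^2}=1$, $\cN_n\lesssim1$ and $\fd_n\to0$. Along a subsequence, $m_n$, $\beta_n$ and the critical points converge, and $F_n\to F$ uniformly and weakly in $H^1_0$. From here on all parameters denote their limits. Thus $c$ is real, $\rho=|x-x_c|$, and $\beta=\alpha=0$ is allowed. We have $\|F\|_{L^2}=1$, and by lower semicontinuity
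\begin{equation}\label{eq:limit}
\int\rho^{2\alpha-1}|\dot F|^2+\Lambda\int\rho^{2\alpha-2}|F|^2<\infty ,
\end{equation}
where the second term is omitted if $\Lambda=0$. On each side of $s_c$, the function $\phi=g\rho^\alpha F$ solves $\cH\phi=0$.

We first show that $F(s_c)=0$. This is the boundary condition if $s_c\in\p I$, so let $s_c$ be an interior point.

\bullpar{Case $\cJ_c\ne\frac14$} Here $\Lambda>0$ and $\int\rho^{2\alpha-2}=\infty$. Since $F$ is continuous, \eqref{eq:limit} forces $F(s_c)=0$.

\bullpar{Case $\cJ_c=\frac14$} Now $\alpha=\frac12$, and on the side $x>x_c$ the equation reads
\[
\p_s(g^2h\rho\dot F)=g^2\big((m^2-1+V)\rho+Q\big)F .
\]
The coefficient on the right is non-negative by \eqref{eq:S1}. Multiply by $\overline F$ and integrate over this side. The boundary term vanishes at the wall. It also tends to zero along a sequence of points approaching $s_c$, because $F\in H^1$. Thus $\dot F=0$ on this side, so $F=0$ there and $F(s_c)=0$.

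\bullpar{End of proof} Hardy's inequality now gives $\int\rho^{2\alpha-3}|F|^2\lesssim\int\rho^{2\alpha-1}|\dot F|^2$. On either side of $s_c$, put $y=|s-s_c|$ and $Z=(\phi,y\p_y\phi)$. Then
\begin{equation}\label{eq:Z}
\int y^{-3}|Z|^2\,dy<\infty,\qquad y\p_yZ=\big(M+O(y)\big)Z,\qquad M=\begin{pmatrix}0&1\\-\cJ_c&1\end{pmatrix}.
\end{equation}
The eigenvalues of $M$ are $\frac12\pm(\frac14-\cJ_c)^{1/2}$. Their real parts are at most $1$, and they are distinct when equality occurs. Hence $\|e^{aM}\|\le Ce^a$ for $a\ge0$. Gr\"onwall's inequality gives $|Z(y_0)|\le C(y_0/y)|Z(y)|$ for $0<y\le y_0$. If $Z\not\equiv0$, then $|Z(y)|\ge c'y$ with $c'>0$, which contradicts \eqref{eq:Z}. So $\phi$ vanishes on both sides, contradicting $\|F\|_{L^2}=1$.
\end{proof}

\section{Spectrum of the linearised operator}\label{sec:spectrum}

We now complete the proof of Theorem \ref{thm:main}.

\subsection{Absence of unstable eigenvalues in an annulus}

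Assume HC or HK, write $I=(s_1,s_2)$ and fix $\beta\ge0$. Let $\phi$ solve $\cH\phi=0$ with $\phi(s_1)=0$ and $\dot\phi(s_1)=1$, and set $E(c,m)=\phi(s_2)$. This function is holomorphic in $\{\Im c>0\}$ and jointly continuous in $(c,m)$. It vanishes exactly when $\cH$ has a kernel in $Y$.

\begin{proposition}\label{prop:nozeros}
$E(c,m)\neq0$ for all $\Im c>0$ and all real $m\ge1$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:howard}, every zero satisfies $m\Im c<\ep_1$. By Lemmas \ref{lem:fragile} and \ref{lem:above} and Proposition \ref{prop:LAP}, every zero then lies in the compact set
\[
\mathcal K=\{\min\Omega\le\Re c\le\max\Omega,\ \delta_0\le\Im c\le\ep_1\},
\]
which does not depend on $m$. Apply the argument principle on a contour in the upper half-plane that surrounds $\mathcal K$. It shows that the number of zeros is constant for $m\in[1,\infty)$. For $m>\ep_1/\delta_0$ there are none.
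\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} under HC or HK]
By Section \ref{sec:easy} and Proposition \ref{prop:LAP}, it remains to consider
\[
c\in\mathcal K,\qquad1\le m\le\ep_1/\delta_0,\qquad0\le\beta\le\beta_0 .
\]
On this compact set, $\cH:H^1_0\to H^{-1}$ is a norm-continuous family of Fredholm operators of index zero. They are injective by Proposition \ref{prop:nozeros}, so their inverses are uniformly bounded.
\end{proof}

\subsection{Columnar vortices}

When $j$ is non-increasing, one can choose $\alpha$ so that every term in \eqref{eq:identity} has the same sign. No compactness is then needed.

\begin{proof}[Proof of Theorem \ref{thm:main} under HV]
By Lemma \ref{lem:fragile}, we may assume that \eqref{eq:fragile} fails at some point $s_*$. Take $\sigma=-1$ and $g=1$. Then $\cos\eta=\Re\gamma/|\gamma|$, and $\eta$ increases with $s$. Define $a_1(s)\in[0,\frac12]$ and $a_2(s)<\frac12$ by
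\[
a_1(1-a_1)=\min(\cJ,\tfrac14),\qquad a_2=1-\frac\pi{2\eta},
\]
and let
\[
\alpha=\sup_{s\in\R}\,\min\big(a_1(s),a_2(s)\big)\le\tfrac12 .
\]
We have $(1-h)\Phi\lesssim\min(1,\cJ)$. The failure of \eqref{eq:fragile} therefore gives $\cJ(s_*)\gtrsim\ep^3$ and $-\cos\eta(s_*)\gtrsim\ep^3$. Hence $\alpha\gtrsim\ep^3$.

The function $a_1$ is non-increasing and $a_2$ is increasing. It follows that
\[
\min(a_1,a_2)(s')\le\max(a_1,a_2)(s)\qquad\text{for all }s,s',
\]
so at every point $\alpha$ lies between $a_1$ and $a_2$. There are two cases.
\begin{itemize}
\item Where $a_2\le\alpha\le a_1$, we have $\cJ\ge\alpha(1-\alpha)$ and $0\le(2-2\alpha)\eta\le\pi$.
\item Where $a_1\le\alpha\le a_2$, we have $a_1<\frac12$, so $\cJ\le\alpha(1-\alpha)$, and $\pi\le(2-2\alpha)\eta\le2\pi$.
\end{itemize}
In both cases the last term of \eqref{eq:identity} is non-negative. So is the term containing $G$, by \eqref{eq:Gouter}. Using \eqref{eq:sin},
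\[
\Im\cB_\alpha\ge\int\sin(2\alpha\eta)|\phi|^2\ge2\alpha\ep\int\frac{|\phi|^2}{|\gamma|}.
\]
Combining this with \eqref{eq:Ba}, \eqref{eq:basic} and $\alpha\gtrsim\ep^3$ proves \eqref{eq:main}.
\end{proof}

\section{Growth estimates}\label{sec:growth}

\subsection{Proof of Theorems \ref{thm:growth} and \ref{thm:vortex}}

By Plancherel's theorem in $(\theta,z)$, it suffices to bound $u(t)=e^{tL_{m,k}}u_0$ uniformly in $(m,k)$. Such a bound also excludes unstable eigenvalues.

\bullpar{Case $m=0$} Here we use only that $\Phi\ge0$ and that $\Omega$ and $W$ are bounded. Let $\xi(t)=\int_0^tu_r\,dt'$, so that $u_\theta=u_\theta(0)-W\xi$. By \eqref{eq:lin}, the quantity
\[
\mathcal E=\int\big(|u_r|^2+|u_z|^2+\Phi|\xi|^2\big)\,r\,dr
\]
satisfies $\mathcal E'=4\Re\int\Omega u_\theta(0)\overline{u_r}\,r\,dr$. Hence $\mathcal E^{1/2}\lesssim(1+t)\|u_0\|$ and $\|u(t)\|\lesssim(1+t)^2\|u_0\|$.

\bullpar{Case $m\ge1$} Theorem \ref{thm:main} and \eqref{eq:transfer} give
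\begin{equation}\label{eq:resolvent}
\|v\|\lesssim\ep^{-9}\|(\lambda-L_{m,k})v\|\qquad\text{for }0<\ep=\Re\lambda\le\ep_1 .
\end{equation}
The spectrum of $L_{m,k}$ is compact, and it lies in $\{\Re\lambda\le C_0\}$ by \eqref{eq:C0}. A spectral point of maximal real part is an approximate eigenvalue. By \eqref{eq:resolvent}, the spectrum therefore lies in $\{\Re\lambda\le0\}$, and the resolvent is $O(\ep^{-9})$ on the line $\Re\lambda=\ep$.

Let $\chi$ be smooth, with $\chi(t)=0$ for $t\le0$ and $\chi(t)=1$ for $t\ge1$. Then $(\p_t-L_{m,k})(\chi u)=\chi'u$. Plancherel's theorem in time and \eqref{eq:C0} yield
\[
\int_1^\infty e^{-2\ep t}\|u(t)\|^2\,dt\lesssim\ep^{-18}\int_0^1\|u(t)\|^2\,dt\lesssim\ep^{-18}\|u_0\|^2 .
\]
For $T\ge2$ take $\ep=1/T$. Using \eqref{eq:C0} once more,
\[
\|u(T)\|^2\lesssim\int_{T-1}^T\|u(t)\|^2\,dt\lesssim T^{18}\|u_0\|^2 .
\]
For $T\le2$ the bound follows from \eqref{eq:C0}. The case $m\le-1$ follows by conjugation. \qed

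\subsection{Proof of Theorem \ref{thm:couette}}

Suppose that $\Phi\ge0$. After a reflection we may assume $A\ge0$ and $\Omega\ge0$. If $B=0$, then $C_0=0$ and there is nothing to prove. The modes $m=0$ are stable by the argument above.

Let $B\ne0$ and $m\ge1$. For every $a>0$ the profile $\Omega+a$ satisfies HC. By Proposition \ref{prop:nozeros}, the corresponding function $E$ has no zeros in $\{\Im c>0\}$. As $a\to0$, these functions converge locally uniformly to the one associated with $\Omega$. The limit is not identically zero, because $\cU\to0$ as $|c|\to\infty$. By Hurwitz's theorem it has no zeros. On the other hand, by \eqref{eq:recover} and \eqref{eq:HG}, an unstable eigenfunction would give a non-zero $\phi\in H^1_0$ with $\cH\phi=0$. Hence the flow is spectrally stable.

Conversely, suppose that $\Phi<0$ somewhere. For $m=0$, $k\ne0$ and $\lambda\neq0$, the eigenvalue problem reduces to
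\[
\lambda^2\Big(-\Big(\frac{\phi'}r\Big)'+\frac{k^2\phi}r\Big)=-\frac{k^2\Phi}r\,\phi,\qquad\phi(r_1)=\phi(r_2)=0 .
\]
Maximise $-k^2\int\Phi|\phi|^2r^{-1}\,dr$ over $H^1_0(r_1,r_2)$ under the constraint $\int(|\phi'|^2+k^2|\phi|^2)r^{-1}\,dr=1$. The maximum is positive, and it is attained by compactness. It gives a solution with $\lambda^2>0$, and thus an unstable eigenvalue.

Finally, $r^2\Omega=Ar^2+B$ is affine in $r^2$. Its square is therefore non-decreasing on $[r_1,r_2]$ exactly under the stated conditions on $\Omega(r_1)$ and $\Omega(r_2)$. \qed

\end{document}
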